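\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Automorphisms of blowups in arbitrary dimension]{Automorphisms of blowups of Fano manifolds and of manifolds of Picard number $1$ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be obtained by finitely many blowups along smooth centers from a projective $n$-fold which is Fano or has Picard number $1$. We make no assumption on $n$ or on the centers. We show that every $f\in \Aut(X)$ satisfies $\lambda_p(f)=\lambda_{n-p}(f)$ for all $p$, and that each ratio $\lambda_p(f)/\lambda_{p-1}(f)>1$ has a power which is a Salem number. We also show that, up to finite index and a unipotent kernel, $\Aut(X)$ acts on the N\'eron--Severi group through a product of discrete groups of isometries of real hyperbolic spaces. In particular, a Kazhdan group can act on it only with finite image.

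The main point is that if an exceptional divisor is moved by a reductive group of symmetries of the intersection form, then its orbit gives a Lorentzian subspace which can be split off.

As an application, the automorphisms of Ueno's threefold with $\lambda_1\neq\lambda_2$ are not factors of any automorphism of any such $X$.
\end{abstract}
\maketitle

\section{Introduction}
\label{SectionIntroduction}

Blowups of $\PP^2$ carry many automorphisms of positive entropy (Bedford--Kim \cite{bedford-kim}, McMullen \cite{mcmullen}). Their action on cohomology is governed by the Hodge index theorem: it is an isometry of a Lorentzian lattice, so the entropy is the logarithm of a Salem number. Rational manifolds of higher dimension need not behave in this way. For example, the rational threefold of Oguiso--Truong \cite{oguiso-truong} carries an action of $SL_3(\Z)$, and has automorphisms whose first and second dynamical degrees are different cubic numbers. That threefold is built from a complex torus, not by blowing up $\PP^3$.

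Bedford asked in 2011 whether a smooth blowup of $\PP^3$ can have an automorphism of positive entropy. Motivated by this, Truong \cite{truong} showed that $\lambda_1=\lambda_2$ for automorphisms of ``almost all'' smooth blowups of a threefold which is Fano or has Picard number $1$. The general problem behind this work is the following.

{\bf Question.} Let $X\rightarrow X_0$ be a finite composition of blowups along smooth centers, where $X_0$ is $\PP^n$, or more generally is Fano or has Picard number $1$. How is the action of $\Aut(X)$ on cohomology constrained? Can it resemble that on a torus of dimension $\geq 3$?

For $n=3$, Lesieutre \cite{lesieutre} proved that every automorphism of positive entropy of such an $X$ is imprimitive, which removes the words ``almost all'' from Truong's theorem. For $n\geq 4$, the earlier results restrict the centers. Bayraktar--Cantat \cite{bayraktar-cantat} treat centers of dimension $<(n-2)/2$. Lesieutre--Litt \cite{lesieutre-litt} also allow centers of codimension $\geq 3$ whose exceptional divisors have polyhedral nef cones. Truong \cite{truong1} allows large centers under conditions of negativity and movability. These results say that certain blowups create no new dynamics. Blowups in codimension $2$ do create dynamics in general (see Section \ref{SectionExamples}).

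In this paper we treat all dimensions and all centers. We show that the constraints known for surfaces always persist, so the answer to the second part of the Question is no.

We work over $\C$. Let $X$ be a projective manifold of dimension $n\geq 2$, let $N(X)=NS(X)\otimes\Q$, and let $\omega$ be an ample class. The dynamical degrees of $f\in\Aut(X)$ are
\[
\lambda_p(f)=\lim_{m\rightarrow\infty}\,[(f^m)^*(\omega^p).\omega^{n-p}]^{1/m},\qquad 0\leq p\leq n.
\]
They form a log-concave sequence with $\lambda_0=\lambda_n=1$, and $\lambda_p(f^{-1})=\lambda_{n-p}(f)$. By the theorem of Gromov and Yomdin, the entropy of $f$ is $\max_p\log\lambda_p(f)$. The $n$ ratios $\lambda_p(f)/\lambda_{p-1}(f)$ are called the \emph{multipliers} of $f$. By a \emph{Salem number} we mean a real algebraic integer $\lambda>1$ which is conjugate to $1/\lambda$ and whose other conjugates, if there are any, have modulus $1$. Thus degree $2$ is allowed.

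Our first result concerns a single automorphism.

\begin{theorem}
Let $X_0$ be a projective manifold of dimension $n$ which is Fano or has Picard number $1$. Let $X\rightarrow X_0$ be any finite composition of blowups along smooth centers, and let $f\in\Aut(X)$.

1) We have $\lambda_p(f)=\lambda_{n-p}(f)$ for all $p$. In other words, $f$ and $f^{-1}$ have the same dynamical degrees.

2) Every multiplier of $f$ which is $>1$ has a power which is a Salem number. In particular, this holds for $\lambda_1(f)$ when $f$ has positive entropy.
\label{TheoremDegrees}
\end{theorem}

The second result concerns the whole automorphism group. A \emph{Lorentzian space} is a $\Q$-vector space of dimension $m+1\geq 2$ with a quadratic form of signature $(1,m)$.

\begin{theorem}
Let $X$ be as in Theorem \ref{TheoremDegrees}. There are a subgroup $\Gamma\subset\Aut(X)$ of finite index and Lorentzian spaces $V_1,\ldots,V_r$ (where $r\geq 0$) with the following properties.

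1) The group $\Gamma$ acts on each $V_i$ by isometries and preserves a lattice in it.

2) The semisimplification of the representation $N(X)$ of $\Gamma$ is the direct sum of $V_1,\ldots,V_r$ and a trivial representation.
\label{TheoremGroup}
\end{theorem}

Thus the image of $\Gamma$ in $GL(N(X))$, modulo a normal unipotent subgroup, embeds in a product of discrete subgroups of groups $O(1,m_i)$. This has the following consequence.

\begin{corollary}
Let $X$ be as in Theorem \ref{TheoremDegrees}. Let $\Lambda$ be a discrete group with Kazhdan's property (T), for example a subgroup of finite index in $SL_m(\Z)$ with $m\geq 3$. Then any homomorphism $\Lambda\rightarrow\Aut(X)$ sends a subgroup of finite index into the identity component $\Aut^0(X)$.
\label{CorollaryKazhdan}
\end{corollary}

Rigidity theorems for lattices acting on general K\"ahler manifolds (see \cite{cantat-zeghib}) need the rank to be large compared with the dimension. Corollary \ref{CorollaryKazhdan} has no such hypothesis.

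The third result gives a geometric reason for the symmetry in Theorem \ref{TheoremDegrees}. A \emph{fibration} is a surjective morphism with connected fibers between projective manifolds. Relative multipliers are recalled in Section \ref{SectionPreliminaries}.

\begin{theorem}
Let $X$ and $f$ be as in Theorem \ref{TheoremDegrees}. There are a tower of fibrations
\[
B_t\rightarrow B_{t-1}\rightarrow\cdots\rightarrow B_0=\{pt\}
\]
and a birational morphism $B_t\rightarrow X$, such that $f$ induces an automorphism of every $B_i$, and the relative multipliers of $B_i\rightarrow B_{i-1}$ are
\[
\underbrace{\mu_i,\ldots,\mu_i}_{k_i},\ 1,\ldots,1,\ \underbrace{\mu_i^{-1},\ldots,\mu_i^{-1}}_{k_i}.
\]
Here $k_i\geq 0$, the number of ones may be zero, and if $k_i>0$ then a power of $\mu_i$ is a Salem number.
\label{TheoremTower}
\end{theorem}

In particular, an automorphism of $X$ with two different multipliers $>1$ is imprimitive.

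We now describe the proofs. As in \cite{truong}, we use induction on the blowups and the invariance of the canonical class. The difficulty is that $f$ does not descend along the last blowup $X\rightarrow Y$ when the exceptional divisor $E$ is not periodic. That such a divisor imposes strong numerical conditions is the starting point of \cite{lesieutre}. Let $F(x)=x^n$ be the intersection form on $N(X)$. Since $E$ is contracted, the derivative of $F$ in the direction $E$ factors as $\ell\cdot W$ with $\ell$ linear. Our key lemma says that the semisimple part of an iterate of $f^*$ may move $E$ and $\ell$, but never moves $W$. It follows that the orbit of $E$ gives a Lorentzian subspace $V$, and that $F$ is invariant under all of $SO(V)$. We then cancel the action on $V$. The resulting linear map need not come from an automorphism, but it descends to $N(Y)$, and this is enough for the induction.

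The key lemma uses the Hessian of $F$, which has been applied to extremal contractions by Wi\'sniewski \cite{wisniewski} and by Bisi--Cascini--Tasin \cite{bct,bct2}. To pass from $N(X)$ to the higher dynamical degrees, we use the product formula of Dinh--Nguy\^en \cite{dinh-nguyen} and a relative form of a theorem of Xie \cite{xie}.

Section \ref{SectionPreliminaries} contains preliminaries and Section \ref{SectionMainResults} the proofs. Examples are given in Section \ref{SectionExamples}, and Ueno's threefold is treated in Section \ref{SectionApplication}.

\section{Preliminaries on blowups, algebraic groups and multipliers}
\label{SectionPreliminaries}

\subsection{The intersection form}
Let $X$ be a projective manifold of dimension $n\geq 2$, and write $N=N(X)$. We regard $F(x)=F_X(x)=x^n$ as a polynomial on $N$. We denote by $\partial_w$ the derivative in the direction $w$, and by
\[
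H_x(v,w)=\partial_v\partial_wF(x)=n(n-1)\,v.w.x^{n-2}
\]
the Hessian at $x$. Note that $H_x(w,x)=(n-1)\partial_wF(x)$. The Hodge index theorem says that if $x\in N_\R$ is ample and $0\neq w\in N_\R$, then
\begin{equation}
\partial_wF(x)=0\quad\Longrightarrow\quad H_x(w,w)<0.
\label{EquationHodge}
\end{equation}
Hence $H_x$ is non-degenerate when $x$ is ample, and the linear map $w\mapsto\partial_wF$ is injective.

\subsection{Blowup along a smooth center}
Let $\pi:X\rightarrow Y$ be the blowup along a connected submanifold of codimension $c\geq 2$, with exceptional divisor $E$. Let $\ell$ be the linear form on $N(X)$ given by intersecting with a line in a fiber of $E\rightarrow\pi(E)$. We identify $N(Y)$ with its pullback. Then
\[
N(X)=N(Y)\oplus\Q E,\qquad N(Y)=\ker\ell,\qquad F_Y=F|_{\ker\ell}.
\]
Moreover $\ell(E)=-1$ and $K_X=K_Y+(c-1)E$, so $\ell(K_X)\neq 0$. Since $\dim\pi(E)\leq n-2$, we have $E.y^{n-1}=0$ for all $y\in N(Y)$. Therefore
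\begin{equation}
\partial_EF=\ell\cdot W
\label{EquationW}
\end{equation}
for a non-zero polynomial $W$ with rational coefficients.

\subsection{Algebraic groups}
\label{SubsectionGroups}
Algebraic groups and their representations are defined over $\Q$ unless we say otherwise. A torus is \emph{anisotropic} if it has no non-trivial character defined over $\Q$. We call a connected reductive group $L$ \emph{admissible} if it has a Zariski dense subgroup $\Delta\subset L(\Q)$ which preserves a lattice in every representation of $L$.

Admissible groups arise as follows. Let $\Gamma_0\subset GL(N(X))$ be the image of a group of automorphisms of $X$, and let $G$ be the identity component of its Zariski closure. Then $G$ preserves $F$ and $K_X$. It has a Levi decomposition $G=R_u(G)\rtimes L$ over $\Q$ (see \cite[Section 2.1]{platonov-rapinchuk}). The group $\Gamma_0\cap G$ preserves a lattice in $N(X)$, hence in every representation of $G$ (see \cite[Section 4.1]{platonov-rapinchuk}). So $L\simeq G/R_u(G)$ is admissible, with $\Delta$ the image of $\Gamma_0\cap G$. The semisimplification of $N(X)$ as a representation of $\Gamma_0\cap G$ is the space $N(X)$ with the action through $\Delta\subset L$.

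\begin{lemma}
Let $L$ be admissible.

a) $L$ is generated by anisotropic tori. In particular, its one-dimensional representations are trivial.

b) A representation of $L$ which preserves a definite quadratic form is trivial.
\label{LemmaAdmissible}
\end{lemma}
\begin{proof}
a) For a semisimple element $\gamma\in\Delta$, let $T_\gamma$ be the identity component of the Zariski closure of $\langle\gamma\rangle$. It is a torus, in which some power $\gamma^a$ generates a dense subgroup. The eigenvalues of $\gamma$ in a faithful representation are algebraic units, so $\chi(\gamma^a)$ is a unit for every character $\chi$ of $T_\gamma$. If $\chi$ is defined over $\Q$, then $\chi(\gamma^a)=\pm1$, and so $\chi$ is trivial. Thus $T_\gamma$ is anisotropic.

The tori $T_\gamma$ generate a closed subgroup $L'$. It is normalized by $\Delta$, hence by $L$. The semisimple elements of $\Delta$ are dense in $L$, because those of $L$ contain a dense open set. Their images in $L/L'$ have finite order, and these orders are bounded because $L/L'$ is a linear group over $\Q$. So the connected group $L/L'$ has finite exponent, and is trivial.

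b) The image of $\Delta$ preserves a lattice and a definite form, so it is finite. It is also dense in the image of the connected group $L$.
\end{proof}

\subsection{Relative multipliers}
Let $f$ be an automorphism of a projective manifold $B$, and let $\omega$ be an ample class. Let $Z\subset B$ be either an irreducible invariant subvariety, or a general fiber of a fibration $B\rightarrow B'$ such that $f$ descends to an automorphism $f'$ of $B'$. In both cases the class of $Z$ is $f$-invariant. With $d=\dim Z$, put
\[
\lambda_p(f,Z)=\lim_{m\rightarrow\infty}\,[(f^m)^*(\omega^p).\omega^{d-p}.Z]^{1/m},\qquad 0\leq p\leq d.
\]
In the first case these are the dynamical degrees of $f|_Z$. In the second case they are the relative dynamical degrees of \cite{dinh-nguyen}. We call the $d$ ratios $\lambda_p(f,Z)/\lambda_{p-1}(f,Z)$ the multipliers along $Z$, or in the second case the \emph{relative multipliers}. Their product is $1$, since $\lambda_0(f,Z)=\lambda_d(f,Z)=1$.

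In the second case, the product formula \cite[Theorem 1.1]{dinh-nguyen} reads
\[
\lambda_p(f)=\max_j\lambda_j(f')\lambda_{p-j}(f,Z).
\]
All three sequences are log-concave. So the formula says that \emph{the multipliers of $f$, counted with multiplicity, are those of $f'$ together with the relative multipliers}. It holds more generally for a dominant rational map $B\dashrightarrow B'$ which semi-conjugates $f$ to a rational map $f'$.

For $Z=B$, the next lemma follows from Xie's description \cite{xie} of the multipliers in terms of the big cone. We need the relative case, and give a direct proof. We write $D.Z\equiv 0$ if $D.Z$ has zero intersection with every product of $d-1$ divisor classes on $B$.

\begin{lemma}
Let $A\in N(B)$ be a class whose restriction to $Z$ is big. Let $P$ be a real polynomial such that $(P(f^*)A).Z\equiv 0$. Then every multiplier along $Z$ is the modulus of a root of $P$.
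\label{LemmaMultipliers}
\end{lemma}
\begin{proof}
Let $\mu=\lambda_p(f,Z)/\lambda_{p-1}(f,Z)$. For $m\geq 1$, put
\[
\alpha=(f^m)^*\omega,\qquad\beta=(f^{-m})^*\omega,\qquad a(i,j)=\alpha^i.\beta^j.\omega^{d-i-j}.Z>0.
\]
The numbers $r_m=a(p,0)/a(p-1,0)$ satisfy $r_m^{1/m}\rightarrow\mu$. Since the class of $Z$ is invariant, $a(0,j)=a(d-j,0)$.

For $i+j\leq d-2$ we have
\begin{equation}
a(i+1,j+1)\,a(i,j)\leq 2\,a(i+1,j)\,a(i,j+1).
\label{EquationMixed}
\end{equation}
Indeed, by the Hodge index theorem, the form $\langle x,y\rangle=x.y.\alpha^i.\beta^j.\omega^{d-2-i-j}.Z$ is negative semi-definite on $\omega^\perp$. Write $\alpha=u\omega+\alpha'$ and $\beta=v\omega+\beta'$, with $u,v>0$ and $\alpha',\beta'\in\omega^\perp$. Since $\alpha$ and $\beta$ have positive squares, the Cauchy--Schwarz inequality gives $|\langle\alpha',\beta'\rangle|\leq uv\langle\omega,\omega\rangle$. Hence $\langle\alpha,\beta\rangle\leq 2uv\langle\omega,\omega\rangle$, which is (\ref{EquationMixed}).

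Consider the curve class $c_m=\alpha^{p-1}.\beta^{d-p}.Z$. Repeated use of (\ref{EquationMixed}) gives
\begin{align*}
\frac{\alpha.c_m}{\omega.c_m}&=\frac{a(p,d-p)}{a(p-1,d-p)}\leq 2^d\frac{a(p,0)}{a(p-1,0)}=2^dr_m,\\
\frac{\beta.c_m}{\omega.c_m}&=\frac{a(p-1,d-p+1)}{a(p-1,d-p)}\leq 2^d\frac{a(0,d-p+1)}{a(0,d-p)}=\frac{2^d}{r_m}.
\end{align*}

Write $A=A_<+A_=+A_>$ in $N(B)_\R$, according to the generalized eigenspaces of $f^*$ with eigenvalues of modulus $<\mu$, $=\mu$ and $>\mu$. Assume that no root of $P$ has modulus $\mu$. The classes $D$ with $D.Z\equiv0$ form an $f^*$-invariant subspace, and $P(f^*)$ is invertible on the middle summand. Hence $A_=.Z\equiv 0$.

There are numbers $0<\mu'<\mu<\mu''$ such that
\[
\|(f^m)^*A_<\|=O((\mu')^m),\qquad \|(f^{-m})^*A_>\|=O((\mu'')^{-m}).
\]
Since $\omega$ is ample, there is $C$ independent of $m$ such that $C(\mu')^m\beta-A_<$ and $C(\mu'')^{-m}\alpha-A_>$ are nef. Therefore
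\[
\frac{A.c_m}{\omega.c_m}\leq 2^dC\left(\frac{(\mu')^m}{r_m}+\frac{r_m}{(\mu'')^m}\right)\longrightarrow 0.
\]
On the other hand, $(A-\epsilon\omega)|_Z$ is big for some $\epsilon>0$, so the left-hand side is at least $\epsilon$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}
\label{SectionMainResults}

In the first two lemmas, $\pi:X\rightarrow Y$ is a single blowup, $N=N(X)$, and $E$, $\ell$, $W$ are as in (\ref{EquationW}). A linear map $g$ acts on polynomials by $(gP)(x)=P(g^{-1}x)$. If $g$ preserves $F$, then
\begin{equation}
\partial_{gE}F=(g\ell)\cdot(gW).
\label{EquationTranslate}
\end{equation}

\begin{lemma}
Let $T$ be an anisotropic torus acting on $N$ and preserving $F$ and $K_X$. Then $T$ fixes $W$.
\label{LemmaKey}
\end{lemma}
\begin{proof}
Assume first that $T$ fixes $\ell$. For $t\in T(\C)$, the vector $w=tE-E$ lies in $N(Y)_\C$. The polynomial $\partial_wF=\ell\cdot(tW-W)$ vanishes on $N(Y)_\C$, so $\partial_wF_Y=0$. Hence $w=0$ and $tW=W$.

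From now on, assume that $T$ does not fix $\ell$. We write the characters of $T_\C$ additively. The \emph{weights} of a vector or of a polynomial are the characters for which it has a non-zero component. Let $S\subset N$ and $U\subset N^*$ be the spans of the orbits of $E$ and of $\ell$. They are defined over $\Q$, and the non-zero components $\ell_\chi$ of $\ell$ form a basis of $U_\C$.

Since $K_X$ is fixed and $\ell(K_X)\neq0$, one of the weights of $\ell$ is $0$. Some other weight is non-zero. The sum of all the weights is $0$, because $\det U$ is a character defined over $\Q$. Hence $\dim U\geq 3$.

\medskip
Step 1. \emph{If $\chi\neq 0$ is a weight of $\ell$, then $\ell_\chi(E)\neq 0$.}

The closure of the orbit of $[\ell]$ in $\PP(U_\C)$ is irreducible, has positive dimension, and lies in no hyperplane. A general hyperplane is spanned by its intersection with such a variety \cite[Proposition 18.10]{harris}, and the points of the orbit are dense in this intersection. The ample cone is Zariski dense in $N_\C$. So we can choose an ample $x\in N_\R$ such that
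\[
U_x=\{\varphi\in U_\C:\varphi(x)=0\}
\]
is spanned by the forms $t\ell$, with $t\in T(\C)$, which it contains.

For such a $t$, differentiating (\ref{EquationTranslate}) at $x$ gives
\[
H_x(tE,\cdot)=(tW)(x)\cdot t\ell.
\]
The scalar $(tW)(x)$ is non-zero, because $H_x$ is non-degenerate. Hence every $\varphi\in U_x$ has the form $H_x(w,\cdot)$ with $w\in S_\C$.

Let $U_0\subset U$ be the subspace of forms vanishing on $S$. If $\dim U_0\geq 2$, then $U_x$ contains a non-zero real form $\varphi$ vanishing on $S$. The corresponding $w\in S_\C$ is real and non-zero, and
\[
H_x(w,x)=\varphi(x)=0,\qquad H_x(w,w)=\varphi(w)=0.
\]
This contradicts (\ref{EquationHodge}). So $\dim U_0\leq 1$. Since $U_0$ is defined over $\Q$, the torus acts trivially on it. Finally, an eigenvector $\ell_\chi$ which vanishes at $E$ vanishes on the orbit of $E$. It then lies in $(U_0)_\C$, which forces $\chi=0$.

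\medskip
Fix a total order on the character group, compatible with addition. Let $\alpha$, $\beta$, $\gamma$ be the largest weights of $E$, $\ell$, $W$, and let $\alpha'$, $\beta'$, $\gamma'$ be the smallest ones. The map $w\mapsto\partial_wF$ is injective and equivariant, and the polynomial ring is a domain. So (\ref{EquationW}) gives
\begin{equation}
\alpha=\beta+\gamma,\qquad\alpha'=\beta'+\gamma',\qquad\partial_hF=\delta\cdot W_\gamma,
\label{EquationTop}
\end{equation}
where $h=E_\alpha$, $\delta=\ell_\beta$ and $W_\gamma$ are the components of largest weight. The weights of $\ell$ have sum $0$ and are not all $0$, so $\beta>0$. By Step 1, $\delta(E)\neq0$.

\medskip
Step 2. \emph{We have $\ell(h)\neq0$.}

Assume that $\ell(h)=0$. By (\ref{EquationTop}) we can write $\partial_hF=\delta^jP$, where $j\geq1$ and $P$ is an eigenvector of $T$ not divisible by $\delta$. Then
\[
\delta^{j-1}\bigl(j\,\delta(E)\,P+\delta\,\partial_EP\bigr)=\partial_E\partial_hF=\partial_h(\ell W)=\ell\,\partial_hW.
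\]
The form $\ell$ is not proportional to $\delta$, so it divides the expression in parentheses. Since $\delta(E)\neq0$, it follows that $P$ vanishes on $\ker\ell\cap\ker\delta$. Since $P$ and $\delta$ are eigenvectors, $P$ vanishes on $\ker(t\ell)\cap\ker\delta$ for all $t\in T(\C)$.

Now $\dim U\geq3$, so the restriction of $\ell$ to $\ker\delta$ has at least two different weights. Hence the subspaces $\ker(t\ell)\cap\ker\delta$ form an infinite set of hyperplanes of $\ker\delta$. So $P$ vanishes on $\ker\delta$, which is a contradiction.

\medskip
Step 3. By Step 2, $-\alpha$ is a weight of $\ell$, so $\alpha\leq-\beta'$. The same argument for the opposite order gives $\alpha'\geq-\beta$. By (\ref{EquationTop}),
\[
(\beta-\beta')+(\gamma-\gamma')=\alpha-\alpha'\leq\beta-\beta'.
\]
Hence $\gamma=\gamma'$, that is, $W$ is an eigenvector of $T$. Since $W$ has rational coefficients and $T$ is anisotropic, $W$ is fixed.
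\end{proof}

\begin{lemma}
Let $L$ be an admissible group acting on $N$ and preserving $F$ and $K_X$. Let $V\subset N$ be the span of the vectors $gE-E$, for $g\in L$.

a) $V$ has no non-zero fixed vector. Either $V=0$, or $V$ is a Lorentzian space on which $L$ acts by isometries.

b) $V$ has an $L$-invariant complement $N'$ such that the new action
\[
g\star(v+x)=v+gx\qquad(v\in V,\ x\in N')
\]
preserves $F$, $K_X$, $E$ and $\ell$. In particular, it restricts to an action on $N(Y)$ which preserves $F_Y$ and $K_Y$.
\label{LemmaSplitting}
\end{lemma}
\begin{proof}
By Lemmas \ref{LemmaAdmissible} and \ref{LemmaKey}, $L$ fixes $W$. If $V=0$, then $L$ fixes $E$, hence also $\ell=\partial_EF/W$, and we take $N'=N$. So we assume that $V\neq0$.

a) Let $S$ be the span of the orbit of $E$. Since $L$ is reductive, we can write $E=v_0+E_0$, where $E_0$ is fixed and $v_0$ lies in the sum of the non-trivial irreducible subrepresentations. Then $V$ is the span of the orbit of $v_0$, it has no non-zero fixed vector, and $S=V\oplus\Q E_0$. By Lemma \ref{LemmaAdmissible}, $\dim V\geq2$.

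By (\ref{EquationTranslate}), $W$ divides $\partial_wF$ for every $w\in S$. So there is an $L$-invariant bilinear map $q:S\times N\rightarrow\Q$ such that
\begin{equation}
\partial_wF(x)=q(w,x)\,W(x),\qquad q(E,\cdot)=\ell.
\label{EquationQ}
\end{equation}
The linear form $q(\cdot,K_X)$ is invariant, so it vanishes on $V$. Hence $q(E_0,K_X)=\ell(K_X)\neq0$. Thus $E_0\neq0$ and $\dim S\geq3$.

For $x\in N_\R$, let $S_x=\{w\in S_\R:q(w,x)=0\}$. Differentiating (\ref{EquationQ}) gives
\begin{equation}
H_x(w,w')=q(w,w')\,W(x)\qquad\text{for }w,w'\in S_x.
\label{EquationHessian}
\end{equation}
So $q$ is symmetric on $S_x$ whenever $W(x)\neq0$. The map $w\mapsto q(w,\cdot)$ is injective, so $x\mapsto q(\cdot,x)$ maps $N$ onto $S^*$. Hence $q$ is symmetric on a dense set of hyperplanes of $S_\R$, and therefore on all of them. Since $\dim S\geq3$, any two vectors lie in a hyperplane. Thus $q$ is symmetric on $S$.

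Now take an ample $x$ with $W(x)\neq0$. By (\ref{EquationHodge}), (\ref{EquationQ}) and (\ref{EquationHessian}), $q$ is definite on $S_x$. So it is definite on a subspace of codimension $\leq1$ in $V_\R$. The radical of $q|_V$ is therefore a subrepresentation of dimension $\leq1$. It is fixed by Lemma \ref{LemmaAdmissible} a), so it is $0$. By Lemma \ref{LemmaAdmissible} b), $q|_V$ is not definite. Hence $q|_V$ or $-q|_V$ is Lorentzian.

b) Let $N'=\{x\in N:q(V,x)=0\}$. This is an invariant complement of $V$, since $q|_V$ is non-degenerate. For $u\in\mathfrak{so}(V,q)$, $v\in V$ and $x\in N'$, we have
\[
\partial_{uv}F(v+x)=q(uv,v)\,W(v+x)=0.
\]
So $F$ is invariant under the connected algebraic group $SO(V,q)$, acting trivially on $N'$. The two actions of $g\in L$ differ by an element of this group. Hence the new action preserves $F$.

The fixed vectors $K_X$ and $E_0$ lie in $N'$. So the new action fixes $K_X$ and $E=v_0+E_0$. Finally, $\ell=q(v_0,\cdot)+q(E_0,\cdot)$. The first term vanishes on $N'$. The second term is $L$-invariant and vanishes on $V$. So the new action fixes both terms.
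\end{proof}

Now let $X=X_s\rightarrow\cdots\rightarrow X_1\rightarrow X_0$ be as in Theorem \ref{TheoremDegrees}. We may assume that all the centers are connected and have codimension $\geq2$. Let $e_j\in N(X)$ be the pullback of the exceptional divisor of $X_j\rightarrow X_{j-1}$.

\begin{lemma}
Let $L$ be an admissible group acting on $N(X)$ and preserving $F$ and $K_X$. There is an $L$-invariant decomposition
\[
N(X)=N(X)^L\oplus V_1\oplus\cdots\oplus V_s
\]
such that the following hold for every $j$.

a) Either $V_j=0$, or $V_j$ is a Lorentzian space on which $L$ acts by isometries.

b) $V_j\oplus\cdots\oplus V_s$ is the span of the vectors $ge_i-e_i$, for $g\in L$ and $i\geq j$.
\label{LemmaInduction}
\end{lemma}
\begin{proof}
We use induction on $s$. For $s=0$ we must show that $L$ acts trivially. If $X_0$ has Picard number $1$, this is Lemma \ref{LemmaAdmissible} a). If $X_0$ is Fano, then $L$ fixes the ample class $x=-K_{X_0}$ and preserves $H_x$. This form is negative definite on the orthogonal complement of $x$, so Lemma \ref{LemmaAdmissible} b) applies.

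For $s\geq1$, apply Lemma \ref{LemmaSplitting} to $X\rightarrow Y=X_{s-1}$, and put $V_s=V$. The induction hypothesis for the action $\star$ on $N(Y)$ gives $V_1,\ldots,V_{s-1}$. These spaces are spanned by vectors of the form $g\star y-y$. So they lie in $N'$, where the two actions agree. Since $\star$ fixes $E$, their sum is the whole non-trivial part of $N(X)$ for $\star$, that is, the non-trivial part of $N'$. This gives the decomposition and a). Part b) holds because $ge_i-g\star e_i\in V_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremGroup}]
Apply the construction of Section \ref{SubsectionGroups} to the image of $\Aut(X)$ in $GL(N(X))$, and let $\Gamma\subset\Aut(X)$ be the preimage of $G$. Then apply Lemma \ref{LemmaInduction} to the Levi subgroup $L$, and keep the non-zero $V_j$. The group $\Gamma$ acts on them through $\Delta\subset L$, so it preserves lattices in them.
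\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollaryKazhdan}]
We use three standard facts (see \cite{bhv}). Property (T) passes to quotients and to subgroups of finite index. A discrete nilpotent group with property (T) is finite. An isometric action of a group with property (T) on a real hyperbolic space has a fixed point.

We may assume that $\Lambda$ maps into the group $\Gamma$ of Theorem \ref{TheoremGroup}. Its image in each $O(V_i)$ is bounded and preserves a lattice, so it is finite. Hence a subgroup of finite index acts unipotently on $N(X)$. The image of this subgroup is nilpotent, hence finite. Finally, $\Aut^0(X)$ has finite index in the stabilizer of an ample class \cite{lieberman}.
\end{proof}

The next lemma turns a filtration of $N(X)$ into a tower of fibrations. It does not assume that $X$ is a blowup.

\begin{lemma}
Let $f$ be an automorphism of a projective manifold $X$ with $H^1(X,\mathcal{O}_X)=0$. Let
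\[
0=M^0\subset M^1\subset\cdots\subset M^t=N(X)
\]
be $f^*$-invariant subspaces, each spanned by classes of prime divisors. Then there are a tower of fibrations $B_t\rightarrow\cdots\rightarrow B_0=\{pt\}$ and a birational morphism $B_t\rightarrow X$ with the following properties. The map $f$ induces an automorphism of each $B_i$. Every relative multiplier of $B_i\rightarrow B_{i-1}$ is either $1$ or the modulus of an eigenvalue of $f^*$ on $M^i/M^{i-1}$.
\label{LemmaTower}
\end{lemma}
\begin{proof}
Since $H^1(X,\mathcal{O}_X)=0$, a divisor whose class in $N(X)$ is zero has a principal multiple. We divide the proof into four steps.

\medskip
Step 1: the tower. Let $\mathcal{E}_i$ be the set of prime divisors on $X$ whose classes lie in $M^i$. Consider the field generated over $\C$ by the rational functions all of whose zeros and poles belong to $\mathcal{E}_i$. Let $\K_i$ be its algebraic closure in $\C(X)$. These fields are $f$-invariant and finitely generated, and
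\[
\C=\K_0\subset\K_1\subset\cdots\subset\K_t=\C(X).
\]

The field $\K_i$ defines a dominant rational map on $X$ with irreducible general fibers. The closures of these fibers are points of the Hilbert scheme of $X$. Let $C_i$ be the closure of the set of these points. It is a projective variety with function field $\K_i$, on which $f$ acts biregularly, and $C_t=X$.

Define $B_i$ inductively as a functorial resolution (see \cite{kollar}) of the graph of $C_i\dashrightarrow B_{i-1}$. Then $f$ acts biregularly on $B_i$, and we denote this action by $f$ again. The morphisms between the $B_i$ have connected fibers, since each $\K_i$ is algebraically closed in $\C(X)$.

\medskip
Step 2: divisors on $B_i$ and on $X$. The critical values of $h:B_t\rightarrow B_i$ form a proper invariant closed set. Any prime divisor contained in this set, or in its preimage, is periodic. Hence, if $D\subset B_i$ is a non-periodic prime divisor, then $h^*D$ is the sum of one non-periodic prime divisor, with coefficient $1$, and a divisor with periodic components. The exceptional divisors of $B_t\rightarrow X$ are also periodic. So $D$ determines a non-periodic prime divisor $D^X$ on $X$.

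The map $D\mapsto D^X$ is injective and commutes with $f$. We extend it linearly. For $0\neq\psi\in\K_i$, it sends the non-periodic part of $\dv_{B_i}(\psi)$ to the non-periodic part of $\dv_X(\psi)$.

\medskip
Step 3. \emph{Let $D\subset B_i$ be a non-periodic prime divisor with $D^X\in\mathcal{E}_{i-1}$. Then $D$ does not dominate $B_{i-1}$.}

The iterates of $D^X$ are infinite in number, so their classes are linearly dependent. Hence there is a non-constant function $\psi$ whose divisor is supported on them. After composing with a power of $f$, we may assume that $D^X$ occurs in $\dv_X(\psi)$. By definition, $\psi\in\K_{i-1}$. By Step 2, $D$ occurs in $\dv_{B_i}(\psi)$, which is the pullback of a divisor on $B_{i-1}$. This proves the claim.

\medskip
Step 4: the multipliers. Let $Z$ be a general fiber of $B_i\rightarrow B_{i-1}$. We may assume that $d=\dim Z\geq1$. Choose a transcendence basis $\varphi_1,\ldots,\varphi_d$ of $\K_i$ over $\K_{i-1}$ consisting of functions whose zeros and poles on $X$ belong to $\mathcal{E}_i$. Let $A$ be the sum of their polar divisors on $B_i$. The sections $1,\varphi_1,\ldots,\varphi_d$ of $\mathcal{O}(A)$ define a generically finite map on $Z$, so $A|_Z$ is big.

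Let $P\in\Z[z]$ be the characteristic polynomial of $f^*$ on $M^i/M^{i-1}$. Let $D$ be a non-periodic component of $A$. By Step 2, $D^X\in\mathcal{E}_i$, so the class of $P(f^*)D^X$ lies in $M^{i-1}$. This space is spanned by $\mathcal{E}_{i-1}$. Hence
\[
b\,P(f^*)D^X-R=\dv_X(\psi)
\]
for an integer $b\geq1$, a divisor $R$ supported on $\mathcal{E}_{i-1}$, and a function $\psi$, which then belongs to $\K_i$.

By Step 2, the non-periodic part of $R$ has the form $R_1^X$ for a divisor $R_1$ on $B_i$. Moreover, $b\,P(f^*)D-R_1$ is linearly equivalent on $B_i$ to a divisor with periodic components. By Step 3, no component of $R_1$ dominates $B_{i-1}$. So for all sufficiently divisible $a\geq1$,
\[
\bigl(((f^*)^a-1)P(f^*)D\bigr).Z\equiv0.
\]
This also holds for the periodic components of $A$, and hence for $A$ itself. We conclude by applying Lemma \ref{LemmaMultipliers} to the polynomial $(z^a-1)P(z)$.
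\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremTower}]
We consider two cases.

Case 1: $X_0$ has Picard number $1$ and is not Fano. Then $K_{X_0}$ is nef, so the birational map of $X_0$ induced by $f$ is an isomorphism in codimension $1$ (see \cite[Section 3.8]{kollar-mori}). Hence $f$ permutes the exceptional prime divisors of $X\rightarrow X_0$. These span a hyperplane of $N(X)$, so all eigenvalues of $f^*$ are roots of unity. By Lemma \ref{LemmaMultipliers}, all multipliers are $1$, and we take the tower $X\rightarrow\{pt\}$.

Case 2: $X_0$ is Fano. Then $H^1(X,\mathcal{O}_X)=0$. Apply the construction of Section \ref{SubsectionGroups} to the group generated by $f^*$. Now $G$ is commutative and $L$ is a torus. Choose $a\geq1$ with $(f^*)^a\in G$. The semisimple part $g$ of $(f^*)^{2a}$ belongs to $\Delta\subset L$ and commutes with $f^*$.

Let $V_1,\ldots,V_s$ be given by Lemma \ref{LemmaInduction}. On a non-zero $V_j$, the map $g$ is the square of a Lorentzian isometry. So its eigenvalues have modulus $1$, except possibly for two simple eigenvalues $\nu_j>1$ and $\nu_j^{-1}$. Since $g$ preserves a lattice, $\nu_j$ is an algebraic unit, and its conjugates are eigenvalues of $g|_{V_j}$. Therefore $\nu_j$ is a Salem number. We put $\mu_j=\nu_j^{1/2a}$, and $\mu_j=1$ if there is no such $\nu_j$.

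For $1\leq j\leq s$, let $M_j$ be the smallest $f^*$-invariant subspace containing $e_j,\ldots,e_s$. This gives a filtration
\[
0=M_{s+1}\subset M_s\subset\cdots\subset M_1\subset M_0=N(X).
\]
The classes $e_j,\ldots,e_s$ have the same span as the exceptional prime divisors of $X\rightarrow X_{j-1}$. So every $M_j$ is spanned by classes of prime divisors. It is also invariant under $G$. By Lemma \ref{LemmaInduction} b), we have $V_j\oplus\cdots\oplus V_s\subset M_j$ for $j\geq 1$.

Let $P_j$ be the characteristic polynomial of $g|_{V_j}$. Since $(g-1)e_j\in V_j\oplus\cdots\oplus V_s$, we have
\[
P_j(g)(g-1)e_j\in M_{j+1}.
\]
The quotient $M_j/M_{j+1}$ is spanned by the $f^*$-orbit of $e_j$, and $g$ commutes with $f^*$. So $P_j(g)(g-1)$ is zero on this quotient. Hence the eigenvalues of $f^*$ on $M_j/M_{j+1}$ have moduli in $\{\mu_j,1,\mu_j^{-1}\}$. On $M_0/M_1$ the map $g$ is the identity, so there they have modulus $1$.

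We apply Lemma \ref{LemmaTower} to this filtration. The relative multipliers of each step of the tower belong to a set $\{\mu,1,\mu^{-1}\}$, where $\mu=1$ or a power of $\mu$ is a Salem number. Their product is $1$, so $\mu$ and $\mu^{-1}$ occur equally often.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremDegrees}]
The automorphisms of $X$ and of $B_t$ have the same dynamical degrees. By the product formula, the multipliers of $f$ are obtained by putting together the relative multipliers of all the steps in Theorem \ref{TheoremTower}. This proves 2). It also shows that the list of multipliers is invariant under $\mu\mapsto\mu^{-1}$. Now $\lambda_p(f)$ is the product of the $p$ largest multipliers, and $\lambda_{n-p}(f)$ is the inverse of the product of the $p$ smallest ones. This proves 1).
\end{proof}

\section{Examples}
\label{SectionExamples}

\subsection{The case $X_0=(\PP^2)^k\times\PP^{n-2k}$}
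Let $S_1,\ldots,S_k$ be blowups of $\PP^2$ with automorphisms $h_i$ of positive entropy, as in \cite{bedford-kim,mcmullen}. Then
\[
X=S_1\times\cdots\times S_k\times\PP^{n-2k}
\]
is obtained from the Fano manifold $X_0$ by blowups along smooth centers of codimension $2$. The multipliers of $h_1\times\cdots\times h_k\times id$ are the numbers $\lambda_1(h_i)^{\pm1}$, together with $n-2k$ ones. Theorem \ref{TheoremDegrees} allows at most $\lfloor n/2\rfloor$ multipliers $>1$, and this bound is attained. Replacing the $h_i$ by suitable iterates, we can make these multipliers all different. Then the tower in Theorem \ref{TheoremTower} needs at least $k$ steps.

\subsection{Roots of Salem numbers}
Take all the $(S_i,h_i)$ equal to $(S,h)$, and put $\lambda=\lambda_1(h)$. The automorphism
\[
f(x_1,\ldots,x_k)=(x_2,\ldots,x_k,h(x_1))
\]
of $S^k$ has $\lambda_1(f)=\lambda^{1/k}$. A Salem number generates the same field as any of its powers, and $\lambda^{1/k}\notin\Q(\lambda)$ for large $k$. So for large $k$, $\lambda_1(f)$ is not a Salem number. Hence the power in part 2) of Theorem \ref{TheoremDegrees} cannot be omitted.

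\subsection{Unipotent elements}
The blowup of $\PP^2$ at the nine base points of a general pencil of cubics has a group $\Z^8$ of translations, which acts faithfully and unipotently on $N(X)$. So the semisimplification in Theorem \ref{TheoremGroup} can lose information already for $n=2$. Our results give no bound on the size of the unipotent Jordan blocks in higher dimension.

\section{An application to Ueno's threefold}
\label{SectionApplication}

The arithmetic constraint in Theorem \ref{TheoremDegrees} is inherited by factors and by invariant subvarieties.

\begin{theorem}
Let $h$ be an automorphism of a projective manifold $Y$. Assume that $h$ has a multiplier $>1$ no power of which is a Salem number. Let $X$ and $f$ be as in Theorem \ref{TheoremDegrees}, with $X$ of any dimension.

1) There is no dominant rational map $\phi:X\dashrightarrow Y$ with $\phi\circ f=h\circ\phi$.

2) There is no irreducible $f$-invariant subvariety $Z\subset X$ such that $f|_Z$ is birationally conjugate to $h$.
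\label{TheoremFactors}
\end{theorem}
\begin{proof}
1) By the product formula, the multipliers of $h$ would be multipliers of $f$. This contradicts Theorem \ref{TheoremDegrees}.

2) Apply Lemma \ref{LemmaMultipliers} with $A$ ample and $P$ the characteristic polynomial of $f^*$ on $N(X)$. It shows that the multipliers of $f|_Z$ are moduli of eigenvalues of $f^*$. By the proof of Theorem \ref{TheoremTower}, each such modulus which is $>1$ has a power which is a Salem number. Since multipliers are birational invariants, this proves 2).
\end{proof}

Let $C$ be an elliptic curve with a group automorphism $\sigma$ of order $m\in\{2,3,4,6\}$. For $k\geq3$, let $Y_{k,m}$ be the blowup of $C^k/\langle\sigma\rangle$ at its singular points, where $\sigma$ acts diagonally. This is a projective manifold. Ueno's threefold is $Y_{3,4}$, and the threefold of \cite{oguiso-truong} is $Y_{3,6}$. Both are rational \cite{catanese-oguiso-truong,colliot-thelene,oguiso-truong}. Question 2 of \cite{truong} asks whether $Y_{3,4}$ is a smooth blowup of $\PP^3$, $\PP^2\times\PP^1$ or $\PP^1\times\PP^1\times\PP^1$. The answer is negative by the work of Bisi--Cascini--Tasin \cite{bct} and of Lesieutre \cite{lesieutre}. Theorem \ref{TheoremFactors} shows that the obstruction remains if we change the birational model equivariantly or raise the dimension.

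Indeed, $SL_k(\Z)$ acts on $Y_{k,m}$. Let $h$ be given by the direct sum of the companion matrix of $z^3-z-1$ and an identity matrix. Then $\lambda_1(h)=\theta^2$, where $\theta=1.3247\ldots$ is the real root of this polynomial. Every positive power of $\theta$ has degree $3$, while Salem numbers have even degree. So Theorem \ref{TheoremFactors} applies to $h$. In particular, for any projective manifold $Y'$, the product $Y_{k,m}\times Y'$ is not a smooth blowup of a manifold which is Fano or has Picard number $1$.

More generally, let $h$ be any automorphism of a projective threefold with $\lambda_1(h)\neq\lambda_2(h)$. Assume that $h$ is a factor of some $(X,f)$ as in Theorem \ref{TheoremDegrees}, or is birationally conjugate to the restriction of $f$ to an invariant subvariety. Apply Theorem \ref{TheoremFactors} to $h$ and to $h^{-1}$. After replacing $h$ by an iterate, both $\lambda_1(h)$ and $\lambda_1(h^{-1})$ are Salem numbers. Now $\lambda_1(h)$ is an eigenvalue of $h^*$ on the N\'eron--Severi space, hence so is its conjugate $\lambda_1(h)^{-1}$. This gives $\lambda_1(h^{-1})\geq\lambda_1(h)$, and by symmetry we have equality. Since $\lambda_1(h^{-1})=\lambda_2(h)$, this is a contradiction. Thus no automorphism of Ueno's threefold with $\lambda_1\neq\lambda_2$ can be recovered, in either way, from a smooth blowup of any Fano manifold.

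\end{document}
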